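# Isomorphism of intuitionistic formulae is arithmetic without falsum and undecidable with it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the isomorphism problem for intuitionistic propositional logic, that is, for objects of the free bicartesian closed category. Two formulae without falsum are isomorphic exactly when they are equal as expressions in addition, multiplication and exponentiation of positive integers. Their isomorphism is therefore decidable. With falsum, isomorphism is undecidable.

## 1. Introduction

General proof theory asks when two proofs are equal, and consequently when two formulae are isomorphic. Došen and Petrić [6] answered the first question for proof-net categories by a faithful functor into a category of finite graphs. They later answered the second [7]. We answer the second question for full intuitionistic propositional logic.

Formulae, or *types*, are built from atoms by $0,1,+,\times,\to$. We also write $B^A$ for $A\to B$ and $\neg A$ for $A\to0$. We write $A\cong B$ if there are λ-terms $A\to B$ and $B\to A$ that are mutually inverse modulo βη. Equivalently, $A$ and $B$ are isomorphic in the free bicartesian closed category.

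### Previous results

For $1,\times,\to$, isomorphism coincides with arithmetic equality and is finitely axiomatizable (Soloviev [18]; Bruce, Di Cosmo and Longo [4]). Finite axiomatizations are also known for multiplicative [3] and multiplicative-additive [5] linear logic.

Sums lead to Tarski's high school algebra problem. The *high school identities* (HSI) are the laws of commutative semirings without zero, together with

$$1^x=1,\quad x^1=x,\quad (xy)^z=x^zy^z,\quad (x^y)^z=x^{yz},\quad x^{y+z}=x^yx^z.$$

Wilkie [19] found a true identity that does not follow from them. Gurevič [10] showed that no finite list suffices, although truth is decidable (Macintyre [14]).

Fiore, Di Cosmo and Balat [8] realized the Wilkie–Gurevič identities by isomorphisms, so isomorphism is not finitely axiomatizable either. They also showed that arithmetic equality need not give an isomorphism when $0$ is present. Ilik [12] proved decidability for a subclass on which HSI is complete. He recorded as unknown whether every true identity without $0$ is an isomorphism. Altenkirch [1] discusses an open analogue for dependent types. Scherer [17] proved that equality of *proofs* is decidable. Decidability of isomorphism remained open both with and without $0$.

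### New results

**Theorem A.** *Let $A,B$ be types without $0$. Then $A\cong B$ if and only if $A=B$ holds for all positive integer values of the atoms. In particular, isomorphism of such types is decidable.*

**Theorem B.** *Isomorphism of arbitrary types is undecidable, and is $\Sigma^0_1$-complete. This holds even when $0$ occurs only in the negations of three atoms and $B$ is obtained from $A$ by exchanging two atoms.*

Theorem A also applies to cartesian closed categories with only binary coproducts, since adjoining a strict initial object makes them bicartesian closed.

To prove Theorem A, we construct categories of proofs with finite hom-sets, in which factors can be cancelled by counting (§2). We then show that cancellation is all that HSI lacks (§3). Theorem B is proved independently in §§4–5.

### Results used

We use normalization with commuting conversions [16], the $\Sigma^0_1$-completeness of Post's correspondence problem [15], and the following three theorems.

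- **Scherer [17].** Two terms of the same type are βη-equal if they have the same value whenever the atoms are interpreted by finite, possibly empty, sets.
- **Hardy [11].** A function of one real variable built from real constants, field operations, $\exp$ and $\log$, and defined near $+\infty$, is eventually positive, eventually negative or eventually zero.
- **Ax [2, Theorem 3].** Let $y_1,\dots,y_r$ be real-analytic functions on a connected open subset of $\mathbb R^k$ that are $\mathbb Q$-linearly independent modulo constants. Then
$$\operatorname{trdeg}_{\mathbb R}\mathbb R(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})\ge r+\operatorname{rank}(\partial y_i/\partial x_j).$$

## 2. Local maps and cancellation

In §§2–3, types do not contain $0$, and their atoms are $x_1,\dots,x_k$ with $k\ge1$. A *definable map* $A\to B$ is the family of functions denoted by a term, indexed by the interpretations of the atoms by nonempty finite sets.

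**Lemma 1.** *Terms without $0$ that define the same map are βη-equal.*

*Proof.* We use Friedman's method [9]. Given arbitrary finite sets $X_i$, put $X_i'=X_i+1$. Regard the identity of $X_i$ as a partial surjection $X_i'\to X_i$, and extend it to a logical relation.

This relation is a partial surjection at every type. At $B^A$, lift a function pointwise, using any element of the nonempty set $B(X')$ outside the domain of the relation. Single-valuedness follows from surjectivity at $A$ and single-valuedness at $B$. Hence the value of a closed term at $X'$ determines its value at $X$. Apply Scherer's theorem. ∎

An *index category* $\mathcal D$ has all types as objects and some definable maps as arrows. It must contain the projections and the maps to $1$, be closed under pairing, and have finite hom-sets. A *model* of $\mathcal D$ is a functor $F:\mathcal D\to\mathbf{FinSet}$ preserving finite products.

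For a model $F$ and a tuple $X$ of finite sets, define $A[F,X]$ by interpreting $1,+,\times$ as usual and putting

$$x_i[F,X]=X_i,\qquad B^m[F,X]=B[F,X]^{F(m)}.$$

This is contravariant in $F$ and covariant in $X$. We write $\alpha^*$ and $f_*$ for the two actions.

A *local map* $A\to B$ over $\mathcal D$ is a natural transformation $A[-,-]\to B[-,-]$. A *pointed local map* is defined in the same way, with $X$ ranging over tuples of pointed finite sets and pointed maps.

Each tuple $X$ of nonempty finite sets gives a *standard model* $F_X$, in which $F_X(m)$ is the usual interpretation of $m$. Then $A[F_X,X]$ is the usual interpretation of $A$.

**Lemma 2.** *There are finitely many local maps, and finitely many pointed local maps, from $A$ to $B$. For every local map $\varphi$, the family $\varphi_{F_X,X}$ is definable.*

*Proof.* Fix $A$. For a type $n$, let $\mathrm{Tr}_n$ be the following finite tree of types. Its root is $A$. A node $B_1\times B_2$ or $B_1+B_2$ has children $B_1,B_2$. A node $B^m$ has one child $B$ for each $\gamma\in\mathcal D(n,m)$. A *partial pattern* is a subtree containing the root and at most one child of each sum node. A *pattern* is a maximal partial pattern.

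Given $c\in F(n)$ and $a\in A[F,X]$, take $a$ apart by projecting, removing injections, and evaluating functions at the arguments $F(\gamma)(c)$. This gives a pattern $\operatorname{pat}(c,a)$ and a value $a_u$ at each of its nodes $u$.

*Exploration.* Let $U$ be a partial pattern. Suppose that for each pattern $P\supseteq U$ we have a term $t_P:B$ in variables $c:n$ and $z_u$ ($u\in P$). Then there is a term in $c$ and $z_u$ ($u\in U$) with the following property: in standard models, with $z_u=a_u$, it has the value of $t_{\operatorname{pat}(c,a)}$ whenever $U\subseteq\operatorname{pat}(c,a)$.

This follows by downward induction on $U$. For a missing child of a product node $u$, substitute a projection of $z_u$. For a missing child of an exponential node, substitute $z_u(\gamma c)$. At a sum node without a child, distinguish cases on $z_u$.

*Main induction.* For a pattern $P\subseteq\mathrm{Tr}_n$, consider families $\varphi(c,a)\in B[F,X]$, defined whenever $\operatorname{pat}(c,a)=P$, such that

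$$f_*\varphi(c,a)=\varphi(c,f_*a),\qquad \alpha^*\varphi(\alpha c,a)=\varphi(c,\alpha^*a).$$

We show by induction on $B$, for all $n$ and $P$, that there are finitely many such families. In the unpointed case we also show that each is given in standard models by a term in $c$ and $z_u$ ($u\in P$).

The functor $\mathcal D(n,-)$ is a model. Let $X_P$ consist of the atomic nodes of $P$, sorted by atom, with basepoints added in the pointed case. Let $a_P\in A[\mathcal D(n,-),X_P]$ have pattern $P$ at $\mathrm{id}_n$, with each atomic node as its own value. A pair $(c,a)$ with pattern $P$ gives the Yoneda map $\hat c:\mathcal D(n,-)\to F$ and the map $f:u\mapsto a_u$. We have $\hat c^*a=f_*a_P$, so

$$\hat c^*\varphi(c,a)=f_*\varphi(\mathrm{id}_n,a_P).\tag{1}$$

If $B$ is an atom, (1) says that $\varphi$ selects a fixed $a_u$, or the basepoint. The cases of $1$ and products are immediate. If $B$ is a sum, (1) shows that $\varphi$ always lands in the same summand, and induction applies.

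Let $B=C^m$. The projection $\pi:n\times m\to n$ is surjective in standard models, so $\gamma\mapsto\gamma\pi$ embeds $\mathrm{Tr}_n$ in $\mathrm{Tr}_{n\times m}$. Under this embedding $\operatorname{pat}(c,a)=\operatorname{pat}((c,d),a)\cap\mathrm{Tr}_n$, with the same values at the nodes. The family $((c,d),a)\mapsto\varphi(c,a)(d)$ is natural, and is determined by its restrictions to the finitely many patterns containing $P$. Induction gives finiteness and a term for each restriction. Combine these terms by exploration, and abstract $d$.

Finally take $n=1$, and apply exploration to the partial pattern consisting of the root. ∎

**Lemma 3.** *If $A\times H$ and $B\times H$ are locally isomorphic over $\mathcal D$, then so are $A$ and $B$.*

*Proof.* First work with pointed local maps. They form a category with finite products and finite hom-sets. Every type has a global element, built from basepoints, first injections, pairs and constant functions.

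We use Lovász's counting argument [13]. Let $yC$ be the restriction of $\mathrm{Hom}(-,C)$ to the full subcategory on $\{A,B\}$. These are finite presheaves, $yA\times yH\cong yB\times yH$, and $yH$ has a global element. For every finite presheaf $Z$ we may therefore divide by $|\mathrm{Hom}(Z,yH)|$ to get

$$|\mathrm{Hom}(Z,yA)|=|\mathrm{Hom}(Z,yB)|.$$

The number of maps from $Z$ is the sum, over congruences $\theta$ on $Z$, of the number of injective maps from $Z/\theta$. By induction on the size of $Z$, the numbers of injective maps to $yA$ and to $yB$ agree. Thus $yA$ and $yB$ embed in each other and are isomorphic. Yoneda's lemma gives a pointed local isomorphism $\varphi:A\to B$.

It remains to remove the basepoints. For fixed $F$, induction on types gives, naturally in $X$,

$$A[F,X]=\coprod_{p\in A[F,1]}\mathrm{Hom}(L_p,X),$$

where each $L_p$ is a tuple of finite sets. The same holds for $B$. At $X=1$, the map $\varphi$ matches the summands. On pointed tuples, a summand is represented by $L_p+1$. So on that summand $\varphi$ is precomposition with a pointed bijection $L_{\varphi p}+1\to L_p+1$. This restricts to a bijection $L_{\varphi p}\to L_p$.

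These bijections extend $\varphi$ to all $X$, naturally in $X$. Naturality in $F$ can be checked after the injection $B[F,X]\to B[F,X+1]$, where it is already known. ∎

Let $\mathcal D^+$ consist of the definable maps induced by local maps over $\mathcal D$. By Lemma 2 it is an index category. If $\mathcal D\subseteq\mathcal D'$, restriction of models turns a local map over $\mathcal D$ into one over $\mathcal D'$ that induces the same definable map. Hence $\mathcal D^+\subseteq\mathcal D'^+$.

Let $\mathcal D_0$ be generated by projections, pairing and maps to $1$. Its arrows merely select factors of products, so its hom-sets are finite. It is the least index category. Thus $\mathcal D_{h+1}=\mathcal D_h^+$ defines an increasing chain. Write $A\sim B$ if $A$ and $B$ are locally isomorphic over some $\mathcal D_h$.

**Proposition 4.** *The relation $\sim$ is a congruence contained in $\cong$. It satisfies the high school identities, except possibly $x^{y+z}=x^yx^z$. Moreover, $A\times H\sim B\times H$ implies $A\sim B$.*

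*Proof.* Containment follows from Lemmas 1 and 2, and cancellation from Lemma 3. The usual bijections for the listed identities are natural in $F$ and $X$, because $F$ preserves finite products. Congruence is clear except in exponents. If $m$ and $m'$ are locally isomorphic over $\mathcal D_h$, they are isomorphic in $\mathcal D_{h+1}$. Then $F(m)\cong F(m')$ naturally in models of $\mathcal D_{h+1}$, so $B^m\sim B^{m'}$. ∎

## 3. Cancellation proves every true identity

Let $v(A)$ be the positive analytic function on $\mathbb R_{>0}^k$ denoted by $A$. Hardy's theorem and analytic continuation, applied one variable at a time, show that an identity true on the positive integers is true on the positive reals. In particular, $A\cong B$ implies $v(A)=v(B)$.

This section uses only the algebraic properties in Proposition 4 and the fact that $A\sim B$ implies $v(A)=v(B)$. The use of algebraic independence follows the spirit of Wilkie [19].

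Work with types modulo $\sim$. Their multiplicative monoid is cancellative, so it embeds in its group of fractions. The map $v$ and each operation $S\mapsto S^m$ extend to this group. References to constants, logarithms and independence concern images under $v$.

Let $M_0$ be the monoid generated by the atoms. Let $T_h$ consist of the nonempty sums of elements of $M_h$. Let $M_{h+1}$ be generated by $M_h$ and the elements $S^m$ with $S\in T_h$ and $1\ne m\in M_h$. Let $G_h\subseteq F_h$ be the groups generated by $M_h$ and $T_h$.

**Proposition 5.** *For every $h$, the family $(v(g))_{g\in G_h}$ is linearly independent over $\mathbb R$. Consequently $v$ is injective on $T_h$ and on $F_h$.*

*Proof.* The consequence is immediate, and $h=0$ is the case of Laurent monomials. Assume the statement up to $h$.

*Step 1: leading monomials.* Fix, once for all, a total order compatible with multiplication on the torsion-free abelian group of positive functions. Each $S\in T_h$ is uniquely a sum of elements of $M_h$. Taking the greatest summand is multiplicative, and extends to a retraction $F_h\to G_h$. Let $Q_h$ be its kernel. Then $F_h=G_hQ_h$ and $Q_0\subseteq\dots\subseteq Q_h$.

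For $j\in\{h,h+1\}$, consider the assertion

$$(C_j)\qquad\text{if }g\in G_j,\ q\in Q_h\text{ and }gq\text{ is constant, then }g=1.$$

The assertion $(C_h)$ holds. Indeed, if $gq=S/S'$ is constant, then $S$ and $S'$ involve the same monomials, so the retraction sends $gq$ to $1$.

*Step 2: generators.* Every $g\in G_{h+1}$ has the form

$$g=\prod_{m\in M_h}y_m^{\,m},\qquad y_1\in G_0,\quad y_m\in G_0Q_h,\tag{2}$$

with almost all $y_m=1$. To see this, note that such products form a group. By induction it contains $G_h$. It also contains $g^m$ for $g\in G_h$ and $1\ne m\in M_h$, since $(y^n)^m=y^{nm}$. Here $nm\ne1$, because monomials are at least $1$ on $[1,\infty)^k$. Finally, $S=gq$ gives $S^m=g^mq^m$.

*Step 3: algebraic independence.* Assume $(C_j)$. Start with finitely many elements of $G_j$ and of $Q_h$, including the atoms. For each chosen element of a group $Q_i$, add the monomials in a representation of it as a quotient of elements of $T_i$. For each chosen element of a group $G_{i+1}$, add the exponents and the $Q_i$-factors in a representation (2). This process terminates because the indices decrease.

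We obtain finitely generated groups $G\subseteq G_j$ and $Q\subseteq Q_h$. By $(C_j)$, $v$ is injective on $G$, so $G$ is free abelian. Let $g_1,\dots,g_r$ be a basis of $G$, and let $q_1,\dots,q_s$ be a basis of $Q$ modulo its constant elements.

By $(C_j)$, the $r+s$ logarithms of these elements are $\mathbb Q$-linearly independent modulo constants. Their Jacobian has rank $k$, since $G$ contains the atoms. By construction, these logarithms and their exponentials all lie in

$$\mathbb R(g_1,\dots,g_r,\ \log x_1,\dots,\log x_k,\ \log q_1,\dots,\log q_s).$$

Ax's theorem shows that the $r+k+s$ displayed generators are algebraically independent.

*Step 4: proof of $(C_{h+1})$.* Let $g$ be as in (2), and let $gq$ be constant. Then

$$\log(y_1q)+\sum_{m\ne1}m\log y_m=\text{constant}.$$

Apply Step 3 with $j=h$ to the elements involved. The exponents $m$ are distinct Laurent monomials in the $g_i$. They are therefore linearly independent over the field generated over $\mathbb R$ by the $\log x_i$ and $\log q_i$. Hence $\log y_m=0$ for $m\ne1$, and $y_1q$ is constant. Injectivity on $F_h$ and $(C_h)$ give $g=1$.

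Now apply Step 3 with $j=h+1$. Any finitely many distinct elements of $G_{h+1}$ are distinct Laurent monomials in algebraically independent functions, so they are linearly independent. ∎

**Proof of Theorem A.** Isomorphic types have equal cardinalities in finite sets. Conversely, suppose $A=B$ holds on the positive integers. Using $\sim$ and $x^{y+z}=x^yx^z$, rewrite $A$ and $B$ into isomorphic types $A'$ and $B'$ lying in some $T_h$. Then $v(A')=v(B')$, so $A'\sim B'$ by Proposition 5. Thus $A\cong B$.

To decide isomorphism, search simultaneously for an isomorphism and for an integer counterexample. ∎

The same argument applies to the congruence generated by HSI and cancellation.

**Corollary 6.** *HSI, together with the rule "from $AH=BH$ infer $A=B$", derives every identity of $(\mathbb N_{>0},1,+,\times,\uparrow)$.*

## 4. The reduction for Theorem B

We construct types $A,B$ that can be converted into each other once a *key* of a certain type $W$ is supplied. An isomorphism must compute such a key from its input, and its inverse must recover the key after the conversion. This will be possible exactly when a given instance of Post's problem has a solution. The notation from here on is independent of §§2–3.

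### 4.1 Post's problem as a rule system

Fix finitely many pairs $(\alpha,\beta)$ of nonempty words. Individuals have sort $0$ or $1$. Each predicate takes an individual of sort $0$ followed by one of sort $1$. There are three kinds of *generating rules*:

- create an individual of sort $0$;
- for a letter $a$, given $x$ of sort $0$, create $y$ with $E_a(x,y)$;
- given $y$ of sort $1$, create $x$ with $E_*(x,y)$.

View $E_a(x,y)$ as an edge from $x$ to $y$ labelled $a$, and $E_*(x,y)$ as an unlabelled edge from $y$ to $x$. Write $x\xrightarrow{\alpha}z$ for the conjunction describing a path from $x$ to $z$ with label $\alpha$, using fresh intermediate variables. The endpoint $z$ may have either sort. The *Horn rules* are, for each pair $(\alpha,\beta)$,

$$x\xrightarrow{\alpha}x',\quad x\xrightarrow{\beta}y'\ \Longrightarrow\ S(x',y'),$$

$$S(x,y),\quad E_*(x'',y),\quad x\xrightarrow{\alpha}x',\quad x''\xrightarrow{\beta}y'\ \Longrightarrow\ S(x',y').$$

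The *goal rule* has premises $S(x,y)$ and $E_*(x,y)$. By adding copies $P'$ of predicates and Horn rules $P(x,y)\Rightarrow P'(x,y)$, we arrange that no predicate occurs twice in one rule.

A *forest* is an interpretation of the edge predicates that is acyclic and has at most one edge into each vertex.

**Lemma 7.** *If the instance has a solution, the rules derive the goal from nothing. If the Horn and goal rules derive the goal in some forest, the instance has a solution.*

*Proof.* For the first statement, generate a path spelling the solution. For the second, a derivation of $S(x,y)$ gives paths from one vertex to $x$ and to $y$. Their labels are the two concatenations along a nonempty sequence of pairs. With $E_*(x,y)$, both paths end in $x$. In a forest they must coincide. ∎

### 4.2 The types

Let $R,r_0,r_1$ be the negations of three atoms that occur nowhere else. A *fact* is a product of these types. Put

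$$L=r_0\times r_1,\qquad (c_0,c_1)=(r_0,\ R\times r_1),\qquad(c_0',c_1')=(r_1,\ R\times r_0).$$

Bits are added modulo $2$. Observe that

$$L\vdash c_i'\leftrightarrow c_i,\qquad R\vdash c_i'\leftrightarrow c_{i+1}.\tag{3}$$

Take two disjoint copies $m=1,2$ of the rule system. The *variables* of a rule do not include the individual it creates, and different rules have disjoint variables. Write $s(x)$ for the sort of $x$. Introduce the following distinct atoms:

- *names* $Z_{m,s}$ and *ranks* $N_s,N$, for $s=0,1$;
- a *label* atom $I_G$ for each rule $G$;
- a *payload* atom $Y_P$ for each predicate $P$, and a dummy one for each rule of the first generating kind;
- *guard* atoms $V_g$ for $g=(x,0),(x,1)$, where $x$ is a variable of a rule;
- $O_1,O_2,J,U_0,U_1$.

If $g=(x,b)$ and $x$ belongs to copy $m$, write $Z_g=Z_{m,s(x)}$. The type of *keys* is

$$W=\prod_g(J\times Z_g\to V_g)\ \times\ \prod_{m=1}^2\Big(\prod_{G\text{ in copy }m}I_G\to O_m\Big).$$

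We call its first components *checks* and its last two components *runs*.

The type $A$ is the product of the types of the following *symbols*, where $i$ is a bit:

$$\iota:Z_{m,s}\to N_s,\qquad\iota:N_s\to N,\qquad C_{g,i}:Z_g\to(c_i\to V_g),$$

$$T:J\times N\to c_0+c_1,\qquad\rho:N\times W\to L\times U_0+R\times U_1.$$

In addition, for each rule $G$ of copy $m$ and each assignment $i$ of bits to its variables, there is a symbol $G_i:D_{G,i}\times K_{G,i}\to O_m$. Its *data* have type

$$D_{G,i}=I_G\times\prod_x\Big(N_{s(x)}\times(c_{i(x)}\to V_{x,0})\times(c_{i(x)+1}\to V_{x,1})\Big)\times\prod_{\text{premises }P(x,y)}(c_{i(x)}\times c_{i(y)}\to Y_P).$$

Its *continuation* has type $K_{G,i}$, defined as follows.

- For the goal rule, it is $1$.
- For a Horn rule with conclusion $P(x,y)$, it is $(c_{i(x)}\times c_{i(y)}\to Y_P)\to O_m$.
- For a generating rule with variable $x$, created sort $s$ and created predicate $P$, it is
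$$\prod_{j=0}^1\big(Z_{m,s}\times(c_{i(x)}\times c_j\to Y_P)\to O_m\big).$$
For the rule without a variable, omit $c_{i(x)}$ and use the dummy payload atom.

The type $B$ is obtained by exchanging $r_0$ and $r_1$. Up to the order of the factors of $L$, this replaces every $c_i$ by $c_i'$. We denote its symbols by primes. Both types use the same $W$.

### 4.3 A solution gives an isomorphism

Let $w:W$. For a name or rank $z$, let $\gamma(z)\in\{0,1\}$ be the summand selected by $\rho(z,w)$, suppressing the coercions $\iota$. This case distinction supplies $L$ or $R$. By (3), it therefore supplies $c_i'\leftrightarrow c_{i+\gamma(z)}$.

Define a term $\theta_w:A\to B$ as follows. It leaves $\iota$ and $\rho$ unchanged and adds $\gamma(n)$ to the summand index of $T(j,n)$. It sets

$$C'_{g,i}(z)=C_{g,i+\gamma(z)}(z),\qquad G_i'(d,k')=G_{i+\gamma}(d,k).$$

Here $(i+\gamma)(x)=i(x)+\gamma(n_x)$, where $n_x$ is the rank argument for $x$. For generating rules, $k_j(z,y)=k'_{j+\gamma(z)}(z,y)$. For other rules, $k=k'$. Conversions between equivalent facts are implicit. The same formulas define $\theta'_w:B\to A$. Facts have at most one element in sets, so these maps are mutually inverse in every interpretation in sets.

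Suppose the instance has a solution, and fix a derivation of the goal. We define a key $h:A\to W$. Its check for $g$, at $(j,z)$, distinguishes cases on $T(j,z)$. In case $i$ it applies $C_{g,i}(z)$ to the fact obtained.

Each run follows the derivation. It maintains a name $z_x$ and a bit $t_x$ for each individual $x$. For each derived statement $P(x,y)$ it maintains a variable of type $c_{t_x}\times c_{t_y}\to Y_P$. To apply $G$, it calls $G_i$, where $i$ lists the bits of the individuals involved. It supplies the label, their ranks, the guards $C_{(x,0),t_x}(z_x)$ and $C_{(x,1),t_x+1}(z_x)$, and the premises. The rest of the derivation forms the continuation. In component $j$ of a generating continuation, the new individual receives bit $j$.

The same construction gives $h':B\to W$. In sets we have

$$h'(\theta_wa)=h(a)\qquad\text{for every }w.$$

For checks, the two shifts cancel. For runs, use backward induction along the derivation: the remaining primed term with bits $t_x+\gamma(z_x)$ has the value of the unprimed term with bits $t_x$.

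It follows that $a\mapsto\theta_{h(a)}a$ and $b\mapsto\theta'_{h'(b)}b$ are mutually inverse in sets. By Scherer's theorem, $A\cong B$.

## 5. An isomorphism gives a solution

Let $\Phi:A\to B$ have inverse $\Psi$. We evaluate them at one particular element of an infinite interpretation.

### 5.1 Normal forms

Regard the components of $\Phi$ as *$A$-terms*, built from the symbols of $A$, and those of $\Psi$ as *$B$-terms*. Put them in η-long normal form, using commuting conversions.

We shall interpret the three negated atoms by the empty set and all other atoms by nonempty sets. Facts then denote singletons, and we suppress their proofs. Outside those proofs every context is inhabited in this interpretation, so no subterm has type $0$.

A normal term therefore consists of tuples and abstractions over *bodies*. A body is a finite tree of case distinctions on $T$ or $\rho$, or their primed versions. At each leaf is an injection, or a symbol or variable applied to all its arguments. We call a distinction on $\rho$ or $\rho'$ a *test*, with *answer* $L$ or $R$.

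Call the following types *basic*: facts, names, ranks, labels, $J$, the $U_i$, and the types $c\to Y_P$ with $c$ a fact. Every variable bound inside a body has a basic type.

To control the suppressed proofs we use three Boolean valuations. They make every atom other than the three negated ones true, and are given by this table.

| | $R$ | $r_0$ | $r_1$ | true among $c_0,c_1,c_0',c_1'$ |
|---|---|---|---|---|
| $\omega_L$ | false | true | true | $c_0,\ c_0'$ |
| $\omega_0$ | true | false | true | $c_1,\ c_0'$ |
| $\omega_1$ | true | true | false | $c_0,\ c_1'$ |

All symbol types are true in each valuation. So if the facts in scope are true in one of them, every fact proved there is true in it.

### 5.2 The interpretation

Ranks are natural numbers. Names are pairs (label, rank) of natural numbers. Each $I_G$ is the set of positive integers, and $J$ is a singleton. Payloads are pairs (label, bit), with label in $\mathbb N$. Guards are such pairs in two versions, *unmarked* and *marked*.

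The set $O_m$ consists of the well-founded trees freely generated by two leaves $\ell_0,\ell_1$, a unary *mark*, and nodes $G_i(d,k)$ for the rules of copy $m$. The children of a node are the values of $k$. This determines $W$, and we put $U_0=U_1=W$.

Let $\lambda>0$. A node is *$\lambda$-own* if its label is $\lambda$ and all its guards and premises have label $0$ or $\lambda$. A node $G_i(d,k)$ is *correct* if:

- for each variable $x$, the guard in $V_{x,i(x)}$ has bit $0$;
- each premise $P(x,y)$ with $i(x)=i(y)=0$ has bit $0$.

Equivalently, every guard and premise whose fact is true in $\omega_L$ has bit $0$.

A *$\lambda$-path* starts at the root of a tree and passes through marks. It *escapes*, and stops, at a leaf or at a node that is not $\lambda$-own. At a $\lambda$-own node it proceeds as follows.

- At a goal node it stops.
- At a Horn node with conclusion $P(x,y)$, it goes to $k((\lambda,\max(i(x),i(y))))$.
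- At a generating node it chooses a bit $j$ and a rank $n$, and goes to $k_j((\lambda,n),(\lambda,\max(i(x),j)))$. Take $i(x)=0$ if the rule has no variable.

A tree is *$(\lambda,n)$-good* if every $\lambda$-own node reached by a $\lambda$-path choosing only ranks $\ge n$ is correct. It is *$\lambda$-dirty* if some $\lambda$-path choosing only rank $0$ escapes.

For a key $w$, write $w_m(\lambda)$ for its run $m$ at $(\lambda,\dots,\lambda)$. We define two properties of keys.

- $w$ is *$n$-good* if all its checks return bit $0$ on names of rank $\ge n$, and both $w_m(\lambda)$ are $(\lambda,n)$-good for all sufficiently large $\lambda$.
- $w$ is *dirty* if **both** $w_m(\lambda)$ are $\lambda$-dirty for all sufficiently large $\lambda$.

An $n$-good key is $(n+1)$-good.

Define $a\in A$ as follows. The coercions return the rank. The symbol $T$ always selects summand $0$. The value $C_{g,i}(\lambda,n)$ is the unmarked guard $(\lambda,i)$. Each $G_i$ forms the corresponding node. Finally, $\rho(n,w)$ returns $w$, with answer

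$$L\ \text{ if }w\text{ is dirty, or }n\ge1\text{ and }w\text{ is }(n-1)\text{-good};\qquad R\ \text{ otherwise}.\tag{4}$$

We evaluate $A$-terms at $a$ and $B$-terms at $b=\Phi(a)$. We have $\Psi(b)=a$.

### 5.3 The shape of $b$

For a finite set $\Lambda$ of positive integers, define a logical relation by the following clauses at atoms.

- Two trees are related if, for all positive $\lambda\notin\Lambda$ and all $n$, they agree on being $\lambda$-dirty and on being $(\lambda,n)$-good.
- Two payloads are related if they are equal or both have labels in $\Lambda$.
- Two guards are related if they differ at most in their marking.
- Any two elements of $U_i$ are related. At other atoms the relation is equality.

Every symbol of $a$ is related to itself. For $G_i$ and $\lambda\notin\Lambda$, related arguments give two nodes of which neither is $\lambda$-own, or both are, with the same bits and related children. For $\rho$, definition (4) ignores finitely many $\lambda$. The other symbols are immediate.

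Consequently, *related assignments lead an $A$-term through the same case distinctions.*

Call a continuation *foreign* if there is a finite $\Lambda$ such that each of its values is a leaf or a node with label in $\Lambda$. Any two foreign continuations are related for every sufficiently large finite $\Lambda$.

**Lemma 8.** *The element $b$ has the following properties.*

1. *$\iota'=\iota$ and $\rho'=\rho$. Also $C'_{g,i}(z)=C_{g,i+\gamma_g(z)}(z)$ for some bits $\gamma_g(z)$.*
2. *The tree $G'_i(d,k')$ begins with a nonempty part of bounded height consisting of $G$-nodes with the label, guards and premises of $d$. Below this part are values of $k'$, at arguments supplied by the nodes above them.*
3. *Let $G$ be generating and $k'$ foreign. Then $G_i'(d,k')=G_{\pi(i)}(d,k)$, where*
$$k_j(z,y)=k'_{j+\sigma}(z,y)$$
*whenever $y$ has positive label. The bit $\sigma$ depends only on $i,d,z$ and the label of $y$.*

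*Proof.* (1) Typing forces $\iota'=\iota$. It also forces each $C'_{g,i}(z)$ to be some $C_{g,j}(z)$. Using $\Psi$, each $C_{g,j}(z)$ is some $C'_{g,i}(z)$. So the two values are permuted.

The term for $\rho'$ can obtain an element of $U_i$ only from a test selecting summand $i$. Hence $\rho'(n,w)=\rho(n,\psi_nw)$ for some key $\psi_nw$. By typing, each component of $\psi_nw$, at each argument, either copies the corresponding value of $w$ or is an unmarked value produced by a symbol. Likewise $\rho(n,w)=\rho'(n,\phi_nw)$ for some key $\phi_nw$. Since $\rho$ returns its key, $\psi_n\phi_nw=w$.

Let $w^\bullet$ be obtained by marking all values of $w$. In $\psi_n\phi_nw^\bullet=w^\bullet$, copying must occur everywhere. Thus $\phi_nw^\bullet=w^\bullet$, and $\psi_n$ copies everywhere on $w^\bullet$. As $w$ and $w^\bullet$ are related, it also copies everywhere on $w$. Therefore $\rho'=\rho$.

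(2) In the term for $G_i'$, outside keys, the only available label has type $I_G$. So every body of type $O_m$ ends in a symbol for $G$ or in $k'$. The latter needs a payload that is initially unavailable. Each guard atom and premise atom has exactly one available source. In particular, the symbols $C_{g,j}$ cannot supply these guards: the only names in scope are created names, whose sort differs from that of the rule's variable.

(3) Fix $d$. The root is $G_{\pi(i)}(d,k)$, with $\pi(i)$ independent of the foreign continuation $k'$. Each $k_j(z,y)$ is either another $G$-node or $k'_{s(j)}(z,y)$ for some bit $s(j)$. Add the label of $y$ to $\Lambda$. The logical relation shows that neither this alternative nor $s(j)$ depends on $k'$ or on the bit of $y$.

Let $k_j^\circ$ be constantly $\ell_j$. The term $\Psi$ expresses each $G_i(d,k^\circ)$ as some $G'_{i'}(d,k')$. The values of this $k'$ are leaves or nodes with the label of $d$, so $k'$ is foreign. Hence $\pi$ is surjective, and therefore bijective, and every $i'$ arises in this way. Since $k_j(z,y)=\ell_j$, the second alternative holds and $s(0)\ne s(1)$. ∎

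Part 2 has a consequence that we use twice.

> **(∗)** Suppose a key is given by a $B$-term with basic free variables, and that for some $m$ its only free variables belonging to copy $m$ are names with label $0$. Then it is not dirty.

Indeed, along any $\lambda$-path in run $m$, all labels are $0$ or $\lambda$, and no leaf $\ell_j$ occurs.

### 5.4 The shifts agree

Let $\tau(n)$ be the summand selected by $T'$ at rank $n$.

**Lemma 9.** *We have $\tau(n)=0$ for all sufficiently large $n$.*

*Proof.* Define *$n$-sound* values as follows. Names and ranks must have rank $\ge n$. Guards and payloads must have bit $0$. Trees must be $(\lambda,n)$-good for every $\lambda$. The element of a fact is sound exactly when that fact is true in $\omega_L$. All values of $J$, $I_G$ and $U_i$ are sound. Extend this as a logical predicate to sums, products and functions.

Every symbol of $a$ except possibly $\rho$ is $n$-sound. For $G_i$, sound data make the node correct, and the relevant paths pass only sound arguments to its continuation.

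We claim that an $A$-term with at most $n$ nested occurrences of $\rho$, whose free variables are basic and $n$-sound, is $n$-sound. Use induction on the term, for all $n$. Proofs of facts are covered by §5.1, so the only nonstandard case is $\rho(z,w)$. Basic $n$-sound values are $(n-1)$-sound. By induction $w$ is $(n-1)$-sound, hence $(n-1)$-good. Since $z\ge n$, the answer is $L$, which is sound.

Apply the claim to the term for $T'$. The fact $c_1'$ is false in $\omega_L$, so $\tau(n)=0$ for large $n$. ∎

**Lemma 10.** *We have $\tau(0)=1$, and $\gamma_g(\lambda,n)=\tau(n)$ for all $g,\lambda,n$.*

*Proof.* Fix $g,\lambda,n$, and put $t=\tau(n)$. Suppose that $n=0$ or $\gamma_g(\lambda,n)\ne t$.

Consider $B$-bodies under assignments containing only the following: facts true in $\omega_t$; elements of $J$ or $U_i$; the rank $n$; names $(\lambda,n)$ in the copy of $g$; and names $(0,n)$ in the other copy. We show by induction on the body that the tests leading to its leaf all answer $R$. Distinctions on $T'$ supply $c_t'$, so the leaf is then reached under an assignment of the same kind.

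Consider a test with key $w$. By (∗), $w$ is not dirty. If $n=0$, the answer is $R$. Otherwise evaluate the check of $w$ for $g$ at $(\lambda,n)$. By induction, it reaches a leaf $C'_{g,i}(\lambda,n)$ with all facts in scope true in $\omega_t$. This leaf needs a proof of $c_i'$, so $i=t$. Its bit is $t+\gamma_g(\lambda,n)=1$. Thus $w$ is not $(n-1)$-good, and the answer is again $R$.

Apply this to the component of $\Psi$ for $T$. It selects summand $0$, so $c_0$ is true in $\omega_t$. Hence $t=1$. In particular, $\tau(0)=1$.

Apply it next to the component for $C_{g,0}$ at $(\lambda,n)$, whose fact $c_0$ is true in $\omega_1$. The leaf is $C'_{g,1}(\lambda,n)$, and it must have bit $0$. Hence $\gamma_g(\lambda,n)=1=t$. This rules out $\gamma_g(\lambda,n)\ne t$. ∎

From now on, fix $n$ with

$$\tau(n)=1,\qquad\tau(n+1)=0.$$

### 5.5 A run that cannot distinguish the two ranks

Call an assignment *admissible* if its variables are basic, none has type $J$, all ranks are at most $n+1$, and all labels are positive.

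Some $B$-term of type $W$ is $n$-good and not dirty under an admissible assignment. To see this, evaluate the component of $\Psi$ for some $C_{g,0}$ at the names $(1,0)$ and $(1,n+1)$. Its case tree has no distinction on $T'$, since $J$ is unavailable. By (∗), the keys it tests are not dirty. At rank $0$ all tests answer $R$.

If they all answered $R$ at rank $n+1$, both evaluations would reach the same leaf $C'_{g,i}$. Lemma 10 would give $i+\tau(0)=i+\tau(n+1)=0$, which is impossible. So a test answers $L$ at rank $n+1$, and its key is as required.

Choose such a term $w$ of least size, together with such an assignment. Call a proper subterm of type $W$ *relevant* if it lies inside no check. For relevant subterms under admissible assignments, minimality and (4) give

$$\text{the answer is }L\iff\text{the key is dirty}.\tag{5}$$

**Lemma 11.** *The answers to tests on relevant subterms do not depend on the admissible assignment. After the case distinctions are pruned according to these answers, some run of $w$ uses no free variable of $w$ as a label, as a premise, or as the name in a guard.*

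*Proof.* We show by induction that dirtiness of a relevant subterm, or of $w$ itself, is independent of the admissible assignment. Let $w'$ be such a term. By induction and (5), the tests in its runs have fixed answers. Outside nested checks there are no distinctions on $T'$, since $J$ is unavailable. Pruning leaves two finite trees of rule symbols.

Choose $\lambda$ different from all labels in the assignment. Every continuation in these runs is foreign, because its values are nodes whose labels are among the finitely many in scope. By Lemma 8(2,3), $\lambda$-paths choosing ranks $\le n+1$ follow branches of the pruned term. Conversely, every branch can be followed with any prescribed such ranks, until an escape occurs. Variables bound along the path receive label $\lambda$, so the assignment remains admissible.

An escape occurs exactly at the first symbol that uses a free variable of $w'$ in one of the three stated ways. Thus $w'$ is dirty exactly when both pruned runs contain such a use. This condition is syntactic, which completes the induction. Since $w$ is not dirty, one of its runs contains no such use. ∎

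### 5.6 Extracting a derivation

Fix the pruned run supplied by Lemma 11. Fix $\lambda$ different from the labels in the assignment, and large enough for this run to be $(\lambda,n)$-good. We choose one branch of it, step by step.

Let $\varepsilon$ range over assignments of bits to the names bound on the branch. Give the name $z$ the rank $n+\varepsilon(z)$. For each $\varepsilon$, a $\lambda$-path follows the branch with these ranks. All its nodes are $\lambda$-own and correct.

A *literal of $z$* is a function $\varepsilon\mapsto\varepsilon(z)+\text{constant}$. Its sort is the sort of $z$. Literals will be the individuals of our forest. We use the following elementary observation.

> **(∗∗)** Let $u,v$ be literals of different sorts. A literal of the sort of $u$ that vanishes whenever $u=v=0$ is equal to $u$.

*Variables receive literals.* By Lemma 10, a guard $C'_{g,i}(z)$ has bit $i+1+\varepsilon(z)$, which is a literal. Consider a rule symbol on the branch and one of its variables $x$. Let $\beta_0,\beta_1$ be the bits of its two guards. At every corresponding node $G_i$ on the path, correctness gives $\beta_{i(x)}=0$. So the zero sets of $\beta_0$ and $\beta_1$ cover all assignments, which forces $\beta_1=\beta_0+1$. Consequently $i(x)=\beta_0$ at all these nodes. Denote this literal by $u_x$. It has the sort of $x$.

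For a payload variable $p$ bound on the branch, let $\Omega(p)$ be the set of $\varepsilon$ for which its bit is $0$. If $p$ is used for a premise $P(x,y)$, correctness gives

$$\{u_x=u_y=0\}\subseteq\Omega(p).\tag{6}$$

*Choice of the branch.* Branching occurs only at generating rules. For the rule without a variable, choose either component.

For another generating rule, let $u$ be the literal of its variable, $z$ its new name, and $p$ its new payload. If we choose component $j'$, Lemma 8(3) gives

$$\Omega(p)=\{u=0,\ j'+\sigma=0\}.$$

The data of the rule depend on $\varepsilon$ only at names of the sort of $u$. So $\sigma$ depends only on those names and on $z$. Choose $\varepsilon_0$ with $u(\varepsilon_0)=0$, and then choose $j'$ so that $\varepsilon_0\notin\Omega(p)$.

Suppose that $\{u'=v=0\}\subseteq\Omega(p)$, where $u'$ and $v$ are literals of the sorts of $u$ and $z$. Then $u'=u$ by (∗∗). Moreover, $v$ is a literal of $z$. Otherwise we could adjust $\varepsilon_0$ at the name of $v$ to make $v=0$ without changing $u$ or $\sigma$, contradicting the inclusion.

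*The forest.* For each generating step with a variable, put an edge of the corresponding kind from $u$ to each of the two literals of $z$. Every literal has at most one incoming edge. The graph is acyclic, because the name of $u$ is bound before $z$. It is therefore a forest.

We claim that, for every premise $P(x,y)$ on the branch, $P(u_x,u_y)$ is derivable in this forest. Use induction along the branch, and let $p$ be the payload supplied for that premise.

- If $p$ was bound by a generating rule, (6) and the choice of the branch show that the premise is an edge.
- If $p$ was bound by a Horn rule, then $\Omega(p)=\{u=v=0\}$, where $P(u,v)$ is that rule's conclusion at its literals. This conclusion is derivable by induction. By (6) and (∗∗), $(u,v)=(u_x,u_y)$.

The branch is finite, so it ends with the goal rule. Hence the goal is derivable in a forest, and the instance has a solution by Lemma 7.

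**Proof of Theorem B.** The types $A,B$ are computable from the instance of Post's problem. By §4.3 and §5, they are isomorphic exactly when it has a solution. Isomorphism is recursively enumerable, by enumeration of terms and βη-derivations. ∎

**Corollary 12.** *There are nonisomorphic types that become isomorphic under every interpretation in finite presheaves on every finite category.*

*Proof.* These interpretations can be enumerated, and isomorphism in each is decidable. If they separated all nonisomorphic types, nonisomorphism would be recursively enumerable, contrary to Theorem B. ∎
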